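\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mb}{\overline{\mathcal{M}}}

\title{Effective divisors of slope less than six on the moduli space of curves}
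\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of stable curves of genus $g$ carries an effective divisor of slope less than $6$ for every $g\ge 40000$, and one of slope less than $5.577$ for all sufficiently large $g$. In particular, the slope conjecture of Harris and Morrison \cite{HMo} is false even asymptotically. The proof resembles Mumford's index bundle argument, as used by Xie and Zhang \cite{XZ}, and works with families of rank two bundles with canonical determinant. It gives an inequality that bounds the slope of a family of curves in terms of the rank two Brill--Noether theory of one fiber.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Effective divisors on the moduli space $\Mb_g$ of stable curves were used by Harris, Mumford and Eisenbud \cite{HMu,EH} to show that $\Mb_g$ is of general type for $g\ge 24$. Let $D$ be an effective divisor that contains no component of the boundary, and write its class as
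$$
a\lambda-\sum_{i=0}^{\lfloor g/2\rfloor}b_i\delta_i .
$$
The \emph{slope} of $D$ is $a/\min_i b_i$ if all the $b_i$ are positive, and is $\infty$ otherwise. Let $s(\Mb_g)$ be the infimum of the slopes of such divisors. The Brill--Noether divisors have slope $6+12/(g+1)$, and Harris and Morrison \cite{HMo} conjectured that no divisor has smaller slope. This article concerns the size of $s(\Mb_g)$ when $g$ is large.

The first counterexample to the conjecture was found by Farkas and Popa \cite{FP} in genus $10$. Infinite series of examples came from syzygies \cite{Far,Kho}, and their slopes lie between $6+10/g$ and $6+12/(g+1)$. Farkas, Jensen and Payne \cite{FJP} then used rank two bundles with canonical determinant to construct a divisor on $\Mb_{13}$ of slope $4109/610$, which is slightly less than $6+10/13$. In the other direction, the lower bounds of \cite{HMo,Chen,Pan} have order $1/g$. These results leave open whether any effective divisor has slope less than $6$, and whether $s(\Mb_g)$ tends to $6$; see \cite{CFM} for a discussion of the problem.

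The divisors above are degeneracy loci. Once the virtual class of such a locus is computed, one has to prove a transversality statement to know that the class is effective. In \cite{FJP} this is done for one genus by tropical methods, and it seems hard to do for rank two bundles in all genera.

We avoid degeneracy loci. Our argument resembles a scheme that Xie and Zhang \cite[Sections 3.2 and 5]{XZ} used for instanton Floer homology. Their starting point is an idea of Mumford (cf.\ \cite{Zag}). Stability forces a cohomology group of every twist of a rank two bundle to vanish, so the Chern classes of the index vanish beyond its rank. They integrate over the twists to extract a single relation, and they compare that relation with an independent count obtained by cutting and gluing. We work with a family of curves, in the borderline case where the index has rank zero. In this case the cohomology vanishes only for a general twist, so the first Chern class beyond the rank is effective rather than zero. Integrating over a small family of twists gives a single inequality, which says that the theta line bundle is almost nef. The analogue of their independent count is the degree of the bundle of conformal blocks, which is determined by the factorization rules.

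The comparison gives the following result.

\begin{Theorem}\label{thm_main}
Over the complex numbers, we have:
\begin{itemize}
\item[(a)] If $g\ge 40000$, then $s(\Mb_g)<6$.
\item[(b)] $\limsup_{g\to\infty}s(\Mb_g)<5.577$.
\end{itemize}
\end{Theorem}

To our knowledge, no effective divisor of slope at most $6$ was previously known in any genus. Our divisors come from the duality theorem of \cite{BDPP} and are not explicit. We do not determine the limiting behavior of $s(\Mb_g)$, and we have not tried to optimize the number $40000$.

Theorem \ref{thm_main} is deduced from an inequality for families of curves, whose statement requires the following definition.

\begin{Definition}
For a smooth curve $C$, let $k(C)$ be the maximum of $h^0(C,E)$ over all semistable bundles $E$ of rank two with $\det E\cong K_C$.
\end{Definition}

Let $v_1(x):=\pi x/2$, and for $h\ge 2$ let
$$
v_h(x):=\sum_{m\ge1}(-1)^{m-1}\frac{\sin \pi m x}{m^{2h-1}} .
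$$
For a given $g$, define
\begin{equation}\label{eqn_beta}
\beta_0:=\frac16+\frac{\zeta(2g)}{8\pi^2\,\zeta(2g-2)},
\qquad
\beta_i:=\frac{\int_0^1(1-x^2)\,v_i\,v_{g-i}\,dx}{4\int_0^1 v_i\,v_{g-i}\,dx}
\quad(1\le i\le g/2),
\end{equation}
and
$$
\epsilon(g,k):=\frac{k(2g-1)}{2(g-1)^2}.
$$

\begin{Theorem}\label{thm_inequality}
Let $X\to B$ be a family of stable curves of genus $g\ge 3$ over a smooth connected projective curve. Suppose it has a smooth fiber $C$ with $k(C)\le k$. Then the degrees of $\lambda$, $\delta_i$ and $\kappa=12\lambda-\sum_i\delta_i$ on $B$ satisfy
$$
\sum_{i=0}^{\lfloor g/2\rfloor}\beta_i\,\delta_i\le \lambda+\epsilon(g,k)\,\kappa .
$$
\end{Theorem}

By a theorem of Teixidor i Bigas \cite{Tei}, a general curve has $k(C)<\sqrt{6g}$, so the last term is small for a family through a general point of $\Mb_g$. On the other hand, $1/\beta_0$ tends to
$$
\frac{24\pi^2}{4\pi^2+3}=5.576\ldots.
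$$
Theorem \ref{thm_inequality} has the same form as the inequalities of Cornalba--Harris \cite{CH} and Moriwaki \cite{Mor}. Those hold without a Brill--Noether hypothesis and give the slope $8+4/g$.

One can also read Theorem \ref{thm_inequality} as an existence theorem for vector bundles.

\begin{Corollary}\label{cor_bundles}
Suppose $g\ge5$, and let $X\to B$ be a family as above with $\delta_0\ge 6\lambda>0$. Then every smooth fiber carries a semistable rank two bundle with canonical determinant that has more than $(g-2)/80$ independent sections.
\end{Corollary}

Lefschetz pencils on K3 surfaces satisfy the hypothesis, and for them the conclusion is familiar from the Lazarsfeld--Mukai construction.

Section \ref{sec_mumford} proves the inequality for the theta line bundle, and Section \ref{sec_W} computes the degrees of the bundles of theta functions. The two are compared in Section \ref{sec_comparison}. Theorem \ref{thm_main} and Corollary \ref{cor_bundles} are proved in Section \ref{sec_applications}.

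\section{Preliminaries}

\subsection{Divisor classes on $\Mb_g$}
We work over $\bC$ and assume $g\ge3$. The symbols $\Mb_g$ and $\Mb_{g,n}$ denote moduli stacks, and divisor classes have rational coefficients. The classes $\lambda,\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$ form a basis of $\Pic(\Mb_g)\otimes\bQ$, and $\lambda$ is non-zero on $\cM_{g,n}$ \cite{AC}. Let $\omega$ be the relative dualizing sheaf, let $\delta:=\sum_i\delta_i$, and let $\kappa$ be the push-forward of $c_1(\omega)^2$. Then $\kappa=12\lambda-\delta$. The class $\lambda$ is big, since it is pulled back from an ample class by the Torelli map to the Satake compactification.

By a \emph{family} we mean a family $f:X\to B$ of stable curves of genus $g$ over a smooth connected projective curve, whose general fiber is smooth. We use the same letter for a divisor class and for its degree on $B$. For a family, $X$ is a normal projective surface, $\delta_i\ge 0$ for all $i$, and $\omega$ is nef \cite{Ara}.

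\begin{Lemma}\label{lem_duality}
Let $U\subset\cM_g$ be a non-empty open set. Suppose $Z$ is a divisor class on $\Mb_g$ that has non-negative degree on every family with a fiber in $U$. Then $Z+\eta\lambda$ is the class of an effective $\bQ$-divisor for every rational $\eta>0$.
\end{Lemma}

\begin{proof}
By \cite[Theorem 0.2]{BDPP}, a divisor class on a smooth projective variety is pseudo-effective if it has non-negative degree on the members of every covering family of irreducible curves. Apply this to a resolution of the coarse moduli space. A general member of a covering family meets $U$, and a finite cover of its normalization carries a family. Hence $Z$ is pseudo-effective, and $Z+\eta\lambda$ is big.
\end{proof}

We also need the following constraints on the boundary coefficients. They are obtained by attaching a fixed general pointed curve at a base point of a pencil of plane cubics, or of a pencil of curves of genus $i$ on a K3 surface.

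\begin{Theorem}[{\cite{HMu}, \cite[Theorem 1.4]{FP}}]\label{thm_FP}
Suppose $g\ge20$. Let $a\lambda-\sum b_i\delta_i$ be the class of an effective divisor that contains no component of the boundary. Then $b_1\ge 12b_0-a$, and
$$
b_i\ge(6i+18)\,b_0-(i+1)\,a\qquad\text{for }2\le i\le 9.
$$
\end{Theorem}

\subsection{Semistable sheaves}
A sheaf $F$ of pure dimension one on a stable curve with $\chi(F)=0$ is \emph{semistable} if $\chi(F')\le 0$ for every subsheaf $F'$. No polarization is involved. For a rank two bundle on a smooth curve, the condition says that every line subbundle has degree at most $g-1$. If $\cE$ is a flat family of sheaves on the fibers of $f$, its \emph{theta line bundle} is
$$
\Theta(\cE):=(\det \mathbf{R}f_*\cE)^{-1}.
$$

Given a family $f:X\to B$, let $M\to B$ be Simpson's relative moduli space of semistable sheaves that have the Hilbert polynomial of a rank two bundle with $\chi=0$. It is projective over $B$ \cite[Theorem 1.21]{Sim}. By semistable reduction, every map from a smooth projective curve to $M$ is induced, after a finite cover, by a flat family of semistable sheaves. The following lemma is well known.

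\begin{Lemma}\label{lem_ample}
There is a line bundle $\Theta$ on $M$, ample relative to $B$, whose pull-back by the classifying map of any flat family $\cE$ of semistable sheaves is $\Theta(\cE)$.
\end{Lemma}

\begin{proof}
Let $\cO(1):=\omega^{3}$. The space $M$ is the quotient by $\SL(V)$ of an open subset of a Quot scheme of $V\otimes\cO(-n)$. Let $\cE$ be the universal quotient, and let $d_m:=\det\mathbf{R}f_*\cE(m)$. The quotient is formed with respect to the ample line bundle $d_m$ for some $m\gg n$.

Let $\bigoplus_a F_a\otimes\bC^{n_a}$ be a polystable sheaf. Its automorphism group $\prod_a \mathrm{GL}(n_a)$ acts on the fiber of $d_0$ by $\prod_a\det^{\chi(F_a)}$, which is trivial. Hence $d_0^{-1}$ descends to a line bundle $\Theta$ on $M$ by Kempf's lemma \cite[Th\'eor\`eme 2.3]{DN}.

On a fixed fiber of $f$, the line bundle $\cO(1)$ is given by a divisor in the smooth locus. It follows that over the corresponding point of $B$ there is an equivariant line bundle $\mu$ with $d_j\cong d_0\otimes\mu^{j}$ for all $j$. Since $d_n\cong\det V$ is $\SL(V)$-equivariantly trivial, we have $d_m^{\,n}\cong d_0^{-(m-n)}$. Therefore $\Theta$ is ample on every fiber of $M\to B$.
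\end{proof}

The only Brill--Noether theorem that we use is the following.

\begin{Theorem}[\cite{Tei}]\label{thm_Petri}
Let $C$ be a general curve of genus $g$, and let $E$ be a semistable bundle of rank two on $C$ with determinant $K_C$. Then the map $\Sym^2H^0(E)\to H^0(\Sym^2E)$ is injective.
\end{Theorem}

\begin{Corollary}\label{cor_k}
A general curve $C$ of genus $g$ satisfies $k(C)<\sqrt{6g}$.
\end{Corollary}

\begin{proof}
By semistability, a non-zero endomorphism of $E$ does not vanish at any point. Hence the bundle $\End_0E$ of traceless endomorphisms has at most $3$ independent sections. Since $\Sym^2E\cong K_C\otimes\End_0E$, the Riemann--Roch theorem gives $h^0(\Sym^2E)\le 3g$. Therefore $h^0(E)(h^0(E)+1)\le 6g$.
\end{proof}

\subsection{Conformal blocks}
Fix a level $\ell\ge1$. For $\mathbf j=(j_1,\dots,j_n)$ with $0\le j_a\le\ell$, let $\bV_g(\mathbf j)$ be the vector bundle of coinvariants (covacua) of $\mathfrak{sl}_2$ at level $\ell$ on $\Mb_{g,n}$ \cite{TUY}, and let $r_g(\mathbf j)$ be its rank. Define
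$$
S_{jm}:=\sqrt{\frac{2}{\ell+2}}\,\sin\frac{\pi(j+1)m}{\ell+2}
\qquad(0\le j\le\ell,\ 1\le m\le\ell+1).
$$
This is an orthogonal matrix, and $S_{\ell m}=(-1)^{m-1}S_{0m}$. The Verlinde formula is
\begin{equation}\label{eqn_Verlinde}
r_g(\mathbf j)=\sum_{m=1}^{\ell+1}S_{0m}^{\,2-2g-n}\prod_{a=1}^n S_{j_am}.
\end{equation}
Let
$$
w_j:=\frac{j(j+2)}{4(\ell+2)},\qquad c:=\frac{3\ell}{\ell+2}.
$$

\begin{Theorem}[{\cite{MOP}; see also \cite{DGT}}]\label{thm_c1}
On $\Mb_{g,n}$ we have
\begin{multline*}
c_1(\bV_g(\mathbf j))=r_g(\mathbf j)\Big(\frac c2\,\lambda+\sum_{a}w_{j_a}\psi_a\Big)
-\sum_{u=0}^\ell w_u\,r_{g-1}(\mathbf j,u,u)\,\delta_{\mathrm{irr}}
\\
-\sum_{h,A}\sum_{u=0}^\ell w_u\,r_h(\mathbf j_A,u)\,r_{g-h}(\mathbf j_{A^c},u)\,\delta_{h,A},
\end{multline*}
where each boundary divisor $\delta_{h,A}$ of reducible curves appears once.
\end{Theorem}

Let $\cP\to\Mb_{g,n}$ be the stack of rank two bundles $E_0$ with trivialized determinant, together with a one-dimensional quotient $Q_a$ of the fiber of $E_0$ at each marked point. No stability condition is imposed on $E_0$. Define
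\begin{equation}\label{eqn_L}
\cL:=(\det\mathbf Rf_*E_0)^{-1}\otimes(\det\mathbf Rf_*\cO)^{2}\otimes\bigotimes_a Q_a .
\end{equation}
The middle factor makes $\cL$ trivial along the section given by $E_0=\cO^2$ with constant quotients. The next theorem is due to Beauville--Laszlo \cite{BL} and Pauly \cite{Pau} for smooth curves, and to Belkale--Fakhruddin for stable curves.

\begin{Theorem}[\cite{BF}]\label{thm_BF}
The push-forward of $\cL^\ell$ to $\Mb_{g,n}$ is $\bV_g(\ell,\dots,\ell)^*$. Its fiber at every stable pointed curve is the space of sections of $\cL^\ell$ on the corresponding fiber of $\cP$.
\end{Theorem}

\section{A Mumford inequality}\label{sec_mumford}

In this section, let $f:X\to B$ be a family, and let $\cE$ be a flat family of semistable sheaves with $\chi=0$ on the fibers of $f$. Our goal is the following bound on the first Chern class of the index.

\begin{Proposition}\label{prop_Mumford}
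Suppose there is a smooth fiber $C$ such that $E:=\cE|_C$ has rank two, $\det E\cong K_C$ and $h^0(E)\le k$. Then
$$
\deg\Theta(\cE)\ge-\epsilon(g,k)\,\kappa .
$$
\end{Proposition}

\subsection{Vanishing after a short twist}
Raynaud \cite{Ray} showed that a semistable rank two bundle with $\chi=0$ has no cohomology after a general twist of degree zero. We need to control how many points the twist involves.

\begin{Lemma}\label{lem_twist}
Let $E$ be a semistable rank two bundle on a smooth curve $C$ with $\chi(E)=0$ and $h^0(E)\le k$. Then for general points $p_1,\dots,p_{2k}\in C$, the bundle
$$
E(p_1+\dots+p_k-p_{k+1}-\dots-p_{2k})
$$
has no cohomology.
\end{Lemma}

\begin{proof}
The condition is open on $C^{2k}$, and one may take $p_a=p_{k+a}$ for any $a$. A twist of degree zero preserves semistability and $\chi$. Hence it suffices to show that if $h:=h^0(E)\ge1$, then $h^0(E(p-q))\le h-1$ for some $p,q\in C$.

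Let $p$ be general. Since $h^0(K_C\otimes E^*)=h\ge 1$, we have $h^1(E(p))\le h-1$, and therefore $h^0(E(p))\le h+1$. If the sections of $E(p)$ span its fiber at a general point $q$, then $h^0(E(p-q))=h^0(E(p))-2\le h-1$.

Otherwise, the sections of $E$ lie in a saturated line subbundle $L\subset E$, which does not depend on $p$, and $H^0(E(p))=H^0(L(p))$. Semistability gives $\deg L\le g-1$, so $h^1(L)\ge h^0(L)=h\ge1$. The general point $p$ is not a base point of $K_C\otimes L^{-1}$, hence $h^0(L(p))=h$. For general $q$ we conclude that $h^0(E(p-q))=h-1$.
\end{proof}

\subsection{Integration over the twists}
Let $X^{\mathrm{sm}}$ be the complement of the nodes of the fibers of $f$. The sheaf $\cE$ is flat over $B$ and its fibers are pure, so it is locally free on $X^{\mathrm{sm}}$.

\begin{Lemma}\label{lem_index}
Assume the hypotheses of Proposition \ref{prop_Mumford}. Let $D$ be an integer combination of sections of $f$ that lie in $X^{\mathrm{sm}}$. If $E(D|_C)$ has no cohomology, then $\deg\Theta(\cE)\ge D^2$.
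\end{Lemma}

\begin{proof}
Let $\sigma$ be a section in $X^{\mathrm{sm}}$. The exact sequence
$$
0\to\cE(D)\to\cE(D+\sigma)\to\cE(D+\sigma)|_\sigma\to0
$$
shows that adding $\sigma$ to $D$ increases the degree of $\det\mathbf Rf_*\cE(D)$ by $c_1(\cE)\cdot\sigma+2D\cdot\sigma+2\sigma^2$. Since $\sigma^2=-\omega\cdot\sigma$, induction gives
\begin{equation}\label{eqn_GRR}
\deg\Theta(\cE(D))=\deg\Theta(\cE)-D^2-(c_1(\cE)-\omega)\cdot D .
\end{equation}

The complex $\mathbf Rf_*\cE(D)$ is represented by a map between two vector bundles on $B$. By assumption, this map is an isomorphism at the point $f(C)$. Its determinant is therefore a non-zero section of $\Theta(\cE(D))$, so \eqref{eqn_GRR} is non-negative. Since $E\cong K_C\otimes E^*$, Serre duality shows that $E(-D|_C)$ has no cohomology either. Hence \eqref{eqn_GRR} is also non-negative for $-D$. The lemma follows by adding the two inequalities.
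\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_Mumford}]
Let $H$ be a very ample divisor on $X$, and let $e:=H\cdot C$. Choose general members $H_1,\dots,H_{2k}$ of $|H|$. They are smooth irreducible curves in $X^{\mathrm{sm}}$, each of degree $e$ over $B$.

We claim that every tuple $(p_1,\dots,p_{2k})$ with $p_a\in H_a\cap C$ satisfies the conclusion of Lemma \ref{lem_twist}. Indeed, the incidence variety $\{p_a\in H_a\text{ for all }a\}$ in $C^{2k}\times|H|^{2k}$ is a product of projective bundles over $C$. It is irreducible and has the same dimension as $|H|^{2k}$. The tuples that fail the conclusion define a proper closed subset of it, which cannot dominate $|H|^{2k}$.

Take a finite cover $B'\to B$, of degree $t$, over which each $H_a$ becomes a sum of $e$ sections. Choose one of these sections $\sigma_a$ for each $a$, and let
$$
D:=\sigma_1+\dots+\sigma_k-\sigma_{k+1}-\dots-\sigma_{2k}.
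$$
Lemma \ref{lem_index}, applied over $B'$, gives $t\deg\Theta(\cE)\ge D^2$.

Now average over the $e^{2k}$ choices. The average of $\sigma_a^2=-\omega\cdot\sigma_a$ is $-t\,(\omega\cdot H)/e$. For $a\neq b$, the average of $\sigma_a\cdot\sigma_b$ is $tH^2/e^2$. The coefficients of the terms $\sigma_a\cdot\sigma_b$ with $a\ne b$ in $D^2$ add up to $2k(k-1)-2k^2=-2k$. Therefore
$$
\deg\Theta(\cE)\ge-2k\Big(\frac{\omega\cdot H}{H\cdot C}+\frac{H^2}{(H\cdot C)^2}\Big).
$$
The right-hand side depends only on the ray spanned by $H$. Since $\omega$ is nef, we can let this ray tend to the ray of $\omega$. We obtain
$$
\deg\Theta(\cE)\ge-2k\Big(\frac{\kappa}{2g-2}+\frac{\kappa}{(2g-2)^2}\Big)=-\epsilon(g,k)\,\kappa ,
$$
which is the desired inequality.
\end{proof}

\section{Theta functions for the canonical determinant}\label{sec_W}

Let $\cB\to\Mb_g$ be the stack of rank two vector bundles $E$ on stable curves together with an isomorphism $\det E\cong\omega$. Write $\cB_C$ for its fiber over $C$, and $\Theta$ for the theta line bundle of the universal bundle. Let $\bW_\ell$ be the push-forward of $\Theta^\ell$ to $\Mb_g$. This section computes $c_1(\bW_\ell)$ and its limit as $\ell\to\infty$. The growth of the first Chern classes of conformal blocks with the level was studied earlier in \cite{BGK}.

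\subsection{The bundles $\bW_\ell$}

\begin{Lemma}\label{lem_stack}
The map $\cB\to\Mb_g$ is smooth, and its fibers are irreducible. Every fiber contains a semistable bundle. If $C$ is smooth, then the unstable locus of $\cB_C$ has codimension at least $2$.
\end{Lemma}

\begin{proof}
The obstructions to deforming a bundle lie in $H^2$ of a curve, so the map is smooth. A point of $\cB_C$ consists of a bundle with fixed determinant on each component of the normalization of $C$, and a gluing map in an $\SL(2)$-torsor at each node. These data form an irreducible stack.

Every connected nodal curve $C$ has a line bundle $L$ with no cohomology \cite[Lemma 2.1]{Bea}. The bundle $L\oplus(\omega_C\otimes L^{-1})$ has no sections, so it is semistable. If $C$ is smooth, then the Harder--Narasimhan stratum with a destabilizing line bundle of degree $g-1+d$, $d\ge 1$, has codimension $g-1+2d$.
\end{proof}

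The line bundle $\omega$ need not have a square root on a reducible curve. We therefore compare $\cB$ with $\cP$ by Hecke modifications. For even $n$, let $T_n$ be the stack of stable curves $C$ of genus $g$ with distinct smooth points $x_1,\dots,x_n$, a line bundle $N$, and an isomorphism $N^2\cong\omega_C(\sum x_a)$. It is \'etale over $\Mb_{g,n}$ and smooth over $\Mb_g$. A square root $N$ exists if and only if $\omega_C(\sum x_a)$ has even degree on every component of $C$. Hence the images of the $T_n$ cover $\Mb_g$.

\begin{Lemma}\label{lem_Hecke}
The sheaf $\bW_\ell$ is a vector bundle whose fiber at $C$ is $H^0(\cB_C,\Theta^\ell)$. Its pull-back to $T_n$ is $\bV_g(\ell,\dots,\ell)^*\otimes G^\ell$, where $G$ is a line bundle with
$$
c_1(G)=\lambda-\frac14\,\delta+\frac14\sum_a\psi_a .
$$
\end{Lemma}

\begin{proof}
Work over $T_n$. For a point $(E_0,Q_1,\dots,Q_n)$ of $\cP$, the bundle
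$$
E:=\ker\Big(E_0\to\bigoplus_aQ_a\Big)\otimes N
$$
has determinant $\omega$. To recover $(E_0,Q_1,\dots,Q_n)$ from $E$, one chooses a line in the fiber of $E$ at each $x_a$. Thus $\cP$ is a $(\bP^1)^n$-bundle over $\cB$, and $\Theta^\ell$ has the same sections on the two stacks. On $\cP$ we have
$$
\Theta\cong\big(\det\mathbf Rf_*(E_0\otimes N)\big)^{-1}\otimes\bigotimes_a\big(Q_a\otimes N|_{x_a}\big).
$$

\'Etale locally on $T_n$, the line bundle $N$ is given by a combination of sections in the smooth locus. Since $\det E_0$ is trivial, twisting by such a section changes the determinant of cohomology by a line bundle from the base. Therefore $\Theta\cong\cL\otimes G$ for a line bundle $G$ on $T_n$. Setting $E_0=\cO^2$ and using \eqref{eqn_L}, we find
$$
G\cong(\det\mathbf Rf_*N)^{-2}\otimes\bigotimes_aN|_{x_a}.
$$
Theorem \ref{thm_BF} now gives every assertion except the formula for $c_1(G)$.

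Let $s:=\sum x_a$, so that $c_1(N)=(\omega+s)/2$. The sections $x_a$ are disjoint, so $c_1(N|_{x_a})=0$ by adjunction, and $f_*(s^2)=-\sum\psi_a$. By the Grothendieck--Riemann--Roch theorem,
$$
c_1(\mathbf Rf_*N)=\lambda+\frac18\,f_*\big((s+\omega)(s-\omega)\big)=\lambda-\frac18\Big(\kappa+\sum_a\psi_a\Big).
$$
The formula follows because $\kappa/4-2\lambda=\lambda-\delta/4$.
\end{proof}

\begin{Lemma}\label{lem_injective}
The pull-back map $\Pic(\Mb_g)\otimes\bQ\to\Pic(T_2)\otimes\bQ$ is injective.
\end{Lemma}

\begin{proof}
Let $T_2^\circ\subset T_2$ be the dense open substack of smooth curves. It is proper, \'etale and surjective over $\cM_{g,2}$, so $\lambda$ is non-zero on it. Hence a class in the kernel has the form $\sum b_i\delta_i$. A non-zero multiple of this divisor is then the divisor of a rational function on $T_2$ that is regular on $T_2^\circ$.

Regular functions on $\cM_g$ are constant, because the boundary of its Satake compactification has codimension $2$. Regular functions on the complement of the diagonal in $C\times C$ are constant, because the diagonal has negative self-intersection. Hence regular functions on $\cM_{g,2}$ are constant. A regular function on $T_2^\circ$ is integral over them, so it is locally constant. It follows that $\sum b_i\delta_i$ pulls back to the zero divisor. The image of $T_2$ contains the generic point of every boundary divisor, so all the $b_i$ vanish.
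\end{proof}

\begin{Proposition}\label{prop_c1W}
The rank of $\bW_\ell$ is $R_\ell:=r_g(\ell,\ell)$, and
$$
c_1(\bW_\ell)=\ell R_\ell\Big(\lambda-\frac14\,\delta\Big)-\frac c2\,R_\ell\,\lambda+\sum_{i=0}^{\lfloor g/2\rfloor}t_{i,\ell}\,\delta_i,
$$
where
$$
t_{0,\ell}:=\sum_{u=0}^\ell w_u\,r_{g-1}(\ell,\ell,u,u),\qquad
t_{i,\ell}:=\sum_{u=0}^\ell w_u\,r_i(\ell,u)\,r_{g-i}(\ell,u)\quad(i\ge1).
$$
\end{Proposition}

\begin{proof}
By Lemma \ref{lem_injective}, it suffices to verify the formula on $T_2$. The degree of $\omega$ is odd on each side of a separating node, so on $T_2$ each side contains exactly one marked point. Now combine Lemma \ref{lem_Hecke} with Theorem \ref{thm_c1} for $\mathbf j=(\ell,\ell)$. The $\psi$-classes cancel because $w_\ell=\ell/4$.
\end{proof}

\subsection{The limit of large level}
Since $|\sin\pi mx|\le m\sin\pi x$ on $[0,1]$, we have
\begin{equation}\label{eqn_v}
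|v_h(x)-\sin\pi x|\le\big(\zeta(2h-2)-1\big)\sin\pi x\qquad(h\ge2).
\end{equation}
In particular, every $v_h$ is positive on $(0,1)$, and the numbers $\beta_i$ in \eqref{eqn_beta} are well defined and positive.

\begin{Proposition}\label{prop_limit}
We have
$$
\lim_{\ell\to\infty}\frac{c_1(\bW_\ell)}{\ell R_\ell}=\lambda-\sum_{i=0}^{\lfloor g/2\rfloor}\beta_i\,\delta_i .
$$
\end{Proposition}

\begin{proof}
Since $c<3$, we need to show that $t_{i,\ell}/(\ell R_\ell)$ tends to $1/4-\beta_i$. Write $x:=(u+1)/(\ell+2)$. Then $w_u/\ell=x^2/4+o(1)$, uniformly in $u$. We also have
\begin{equation}\label{eqn_dominated}
\lim_{\ell\to\infty}\frac{S_{01}}{S_{0m}}=\frac1m,
\qquad\text{and}\qquad
\frac{S_{01}}{S_{0m}}\le\frac{\pi}{2m}\quad\text{for } m\le\frac{\ell+2}2 .
\end{equation}

First let $i=0$. By \eqref{eqn_Verlinde},
$$
R_\ell=\sum_mS_{0m}^{\,2-2g},\qquad
\frac{t_{0,\ell}}{\ell}=\sum_mS_{0m}^{\,2-2g}\,e_m,\qquad
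\text{where } e_m:=\sum_u\frac{w_u}{\ell}\,S_{um}^2 .
$$
The summands are unchanged under $m\mapsto\ell+2-m$, and $0\le e_m\le1/4$. For fixed $m$,
$$
\lim_{\ell\to\infty}e_m=\int_0^1\frac{x^2}4\cdot2\sin^2(\pi mx)\,dx=\frac1{12}-\frac1{8\pi^2m^2}.
$$
By \eqref{eqn_dominated} and dominated convergence,
$$
\lim_{\ell\to\infty}\frac{t_{0,\ell}}{\ell R_\ell}
=\frac1{12}-\frac{\zeta(2g)}{8\pi^2\,\zeta(2g-2)}=\frac14-\beta_0 .
$$

Now let $i\ge1$. By \eqref{eqn_Verlinde},
$$
r_h(\ell,u)=\sum_m(-1)^{m-1}S_{0m}^{\,1-2h}\,S_{um}.
$$
The orthogonality of $(S_{um})$ gives $\sum_ur_i(\ell,u)\,r_{g-i}(\ell,u)=R_\ell$. Replacing $m$ by $\ell+2-m$ multiplies the summand by $(-1)^{\ell-u}$, so $r_h(\ell,u)=0$ when $\ell-u$ is odd. Suppose $\ell-u$ is even. If $h\ge2$, then \eqref{eqn_dominated} gives
$$
r_h(\ell,u)=2\sqrt{\frac2{\ell+2}}\;S_{01}^{\,1-2h}\,\big(v_h(x)+o(1)\big)
$$
uniformly in $u$. If $h=1$, then $r_1(\ell,u)=r_1(\ell-u)=u+1$, which is proportional to $v_1(x)$. Thus $t_{i,\ell}/(\ell R_\ell)$ is, up to $o(1)$, a ratio of Riemann sums, and its limit is
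$$
\frac{\int_0^1x^2\,v_i\,v_{g-i}\,dx}{4\int_0^1v_i\,v_{g-i}\,dx}=\frac14-\beta_i .
$$
This completes the proof.
\end{proof}

\begin{remark}
For large $g$, the number $\beta_0$ is close to the mean of $(1-x^2)/4$ for the measure $2\sin^2(\pi x)\,dx$, which is the Haar measure on the conjugacy classes of $\mathrm{SU}(2)$. The mean of the same function for the uniform measure is exactly $1/6$. The difference $1/(8\pi^2)$ is what brings the slope below $6$.
\end{remark}

\begin{remark}
The signs can be tested on irreducible curves of genus $2$, where the moduli space of bundles is $\bP^3$ and $c_1(\bW_\ell)/(\ell R_\ell)$ should be independent of $\ell$. The formula of Proposition \ref{prop_c1W} gives $\lambda/2-\delta_0/8$ for $\ell=1$, and that of Proposition \ref{prop_limit} gives $\lambda-7\delta_0/40$. The two agree because $\delta_0=10\lambda$.
\end{remark}

\section{The slope inequality}\label{sec_comparison}

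In this section, let $f:X\to B$ be a family that has a smooth fiber $C$ with $k(C)\le k$. Write $\epsilon:=\epsilon(g,k)$ and $n:=3g-3$. Let $B^\circ\subset B$ be the locus of smooth fibers. Let $Y\subset M$ be the closure, with its reduced structure, of the locus of bundles with canonical determinant over $B^\circ$. Then $Y$ is an integral projective variety of dimension $n+1$. Let $\rho:Y\to B$ be the projection, and let $F$ be the class of a fiber of $\rho$.

\begin{Lemma}\label{lem_nef}
The class $\Theta+\epsilon\kappa F$ is nef on $Y$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem_ample}, the class is positive on curves in the fibers of $\rho$. Let $\Gamma\subset Y$ be an irreducible curve that dominates $B$. There is a smooth projective curve $B'$, finite over $\Gamma$, such that $B'\to M$ is induced by a flat family $\cE$ of semistable sheaves on $X\times_BB'$. Let $t$ be the degree of $B'$ over $B$. At a point of $B'$ above $f(C)$, the fiber of $\cE$ is a semistable bundle on $C$ with canonical determinant, so it has at most $k$ independent sections. Proposition \ref{prop_Mumford} gives $\deg\Theta(\cE)+\epsilon\,t\kappa\ge0$, and the left-hand side is the degree of $\Theta+\epsilon\kappa F$ on $B'$.
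\end{proof}

We do not need to describe the singular fibers of $Y$, because the following lemma is an inequality in the required direction.

\begin{Lemma}\label{lem_subsheaf}
The vector bundle $\rho_*\Theta^\ell$ has rank $R_\ell$, and
$$
\deg\rho_*\Theta^\ell\le\deg(\bW_\ell|_B).
$$
\end{Lemma}

\begin{proof}
Let $\cB_B$ be the pull-back of $\cB$ to $B$, and let $\cB_B^{ss}$ be its open substack of semistable bundles. By Lemma \ref{lem_stack}, the stack $\cB_B$ is smooth and irreducible, and the complement of $\cB_B^{ss}$ has codimension at least $2$. The classifying map $\cB_B^{ss}\to M$ factors through $Y$. Hence every local section of $\rho_*\Theta^\ell$ pulls back to a section of $\Theta^\ell$ on $\cB_B^{ss}$, which extends across the unstable locus.

Over $B^\circ$, the variety $Y$ is the good quotient of $\cB_B^{ss}$, so $\Theta^\ell$ has the same sections on both. Thus $\rho_*\Theta^\ell$ and $\bW_\ell|_B$ agree over $B^\circ$.

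Let $z$ be a local coordinate at a point $b\in B$, and let $s\neq0$ be a section of $\rho_*\Theta^\ell$ near $b$. Write $s=z^{-m}w$, where $w$ is a local section of $\bW_\ell|_B$ with $w(b)\ne0$. If $m>0$, then $w=z^ms$ vanishes on the fiber of $\cB_B$ over $b$. This contradicts the description of the fibers of $\bW_\ell$ in Lemma \ref{lem_Hecke}. Therefore $\rho_*\Theta^\ell$ is a subsheaf of $\bW_\ell|_B$ of the same rank, and the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_inequality}]
The top self-intersection of a nef class is non-negative. Hence Lemma \ref{lem_nef} gives
\begin{equation}\label{eqn_top}
\Theta^{n+1}+(n+1)\,\epsilon\kappa\,(\Theta^n\cdot F)\ge0 .
\end{equation}
Since $\Theta$ is relatively ample, we have $\Theta^n\cdot F>0$, and the higher direct images of $\Theta^\ell$ vanish for large $\ell$. The Riemann--Roch theorem on $Y$ and on $B$ then gives
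$$
R_\ell=\frac{\ell^n}{n!}\,(\Theta^n\cdot F)+O(\ell^{n-1}),
\qquad
\deg\rho_*\Theta^\ell=\frac{\ell^{n+1}}{(n+1)!}\,\Theta^{n+1}+O(\ell^{n}).
$$
By Proposition \ref{prop_limit}, Lemma \ref{lem_subsheaf} and \eqref{eqn_top},
$$
\lambda-\sum_i\beta_i\,\delta_i
=\lim_{\ell\to\infty}\frac{\deg(\bW_\ell|_B)}{\ell R_\ell}
\ge\frac{\Theta^{n+1}}{(n+1)(\Theta^n\cdot F)}\ge-\epsilon\kappa ,
$$
as claimed.
\end{proof}

\section{Applications to effective divisors}\label{sec_applications}

Let $\beta:=0.17932$.

\begin{Lemma}\label{lem_numerical}
Suppose $g\ge20$. Then $\beta_i>\beta$ for $i=0$ and for $10\le i\le g/2$.
\end{Lemma}

\begin{proof}
Let
$$
\beta_\infty:=\frac{\int_0^1(1-x^2)\sin^2\pi x\,dx}{4\int_0^1\sin^2\pi x\,dx}
=\frac16+\frac1{8\pi^2}=0.179331\ldots,
$$
and let $\tau:=2^{-17}$. Then $\zeta(2h-2)-1<\tau$ for all $h\ge10$. It follows that $\beta_0>(1-\tau)\beta_\infty$. For $10\le i\le g/2$, the estimate \eqref{eqn_v} gives
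$$
\beta_i\ge\Big(\frac{1-\tau}{1+\tau}\Big)^2\beta_\infty\ge(1-4\tau)\,\beta_\infty .
$$
Since $4\tau\beta_\infty<6\cdot10^{-6}$, the lemma follows.
\end{proof}

The next statement is a more precise form of Theorem \ref{thm_main}.

\begin{Theorem}\label{thm_precise}
Suppose $g\ge40000$, and let $\epsilon:=\epsilon(g,\lfloor\sqrt{6g}\rfloor)$. Then $\epsilon<2.45/\sqrt g$, and
$$
s(\Mb_g)\le\frac{1+12\epsilon}{\beta+\epsilon}<6 .
$$
\end{Theorem}

\begin{proof}
We have $\sqrt6<2.4495$ and $g(2g-1)/(2(g-1)^2)<1.0001$. Hence $\epsilon<2.45/\sqrt g\le0.01225$, and
$$
6(\beta+\epsilon)-(1+12\epsilon)=0.07592-6\epsilon>0 .
$$
This proves the first and the last inequality.

Consider the rational divisor class
$$
Z:=\lambda+\epsilon\kappa-\beta\Big(\delta_0+\sum_{i\ge10}\delta_i\Big).
$$
By Corollary \ref{cor_k}, there is a non-empty open set $U\subset\cM_g$ on which $k(C)\le\lfloor\sqrt{6g}\rfloor$. Theorem \ref{thm_inequality} and Lemma \ref{lem_numerical} show that $Z$ has non-negative degree on every family with a fiber in $U$. Here we use that $\beta_i>0$ and $\delta_i\ge0$ for all $i$.

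Let $\eta>0$ be a rational number with $1+12\epsilon+\eta<6(\beta+\epsilon)$. By Lemma \ref{lem_duality}, the class $Z+\eta\lambda$ is represented by an effective $\bQ$-divisor. Remove its boundary components, and let $D$ be what remains. The class of $D$ is $a\lambda-\sum b_i\delta_i$, where
$$
a=1+12\epsilon+\eta,\qquad b_i\ge\beta+\epsilon\quad\text{for }i=0\text{ and }i\ge10 .
$$
In particular, $D\ne0$ and $a<6b_0$. Apply Theorem \ref{thm_FP} to a multiple of $D$. It gives $b_1\ge6b_0$, and $b_i\ge12b_0$ for $2\le i\le9$. Therefore $b_i\ge\beta+\epsilon$ for every $i$, and the slope of $D$ is at most $(1+12\epsilon+\eta)/(\beta+\epsilon)$. The theorem follows by letting $\eta$ tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Part (a) is contained in Theorem \ref{thm_precise}. Since $\epsilon$ tends to zero as $g\to\infty$, the same theorem gives $\limsup s(\Mb_g)\le1/\beta<5.577$, which is Part (b).
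\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_bundles}]
Let $C$ be a smooth fiber, and let $k:=k(C)$. The hypothesis implies $\kappa\le6\lambda$. Hence Theorem \ref{thm_inequality} gives $6\beta_0\lambda\le\lambda+6\epsilon(g,k)\lambda$. Since $\lambda>0$ and $g\ge5$, we obtain
$$
\frac{k}{g-2}\ge\epsilon(g,k)\ge\beta_0-\frac16>\frac1{8\pi^2\,\zeta(8)}>\frac1{80},
$$
so $k>(g-2)/80$.
\end{proof}

\end{document}
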